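# The deformation components of Gorenstein toric threefold singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the reduced miniversal base space of every Gorenstein toric threefold singularity. Its irreducible components are given by explicit formulas in terms of Laurent polynomials and their mutations. The smoothing components correspond bijectively to the 0-mutable Laurent polynomials with the given Newton polygon. This proves Conjecture A of Corti, Filip and Petracci.

## 1. Introduction

Let $N\cong\mathbb Z^2$ have dual lattice $M$, and let $F\subset N_{\mathbb R}$ be a lattice polygon. The cone over $F$ defines a Gorenstein affine toric threefold $X$ over $\mathbb C$, with toric boundary $\partial X$. Its coordinate ring is the centre of the Jacobian algebra of any consistent dimer model with perfect matching polygon $F$ [Br].

Higashitani and Nakajima [HN] lifted mutations of polygons to dimer models, motivated by the expectation that mutations govern deformations. For del Pezzo surfaces, a proof of this expectation is sketched in [C]. For $X$ itself, it takes the following form.

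**Conjecture A [CFP].** *The smoothing components of the miniversal deformation space of $X$ are in canonical bijection with the 0-mutable Laurent polynomials with Newton polygon $F$.*

The *0-mutable* polynomials are those generated from monomials and the binomials $1+w^v$, with $v\in N$ primitive, by products and by mutations of irreducible polynomials.

**Previous results.** Altmann [A] determined the versal deformation when the singularity is isolated, that is, when all edges of $F$ have length one. In the non-isolated case, examples were computed in [CFP], and smoothings were constructed or studied in [CHP, Gr]. The strongest general result is due to Filip [F1]. He attaches a formal deformation to a Laurent polynomial $f$ and proves that its general fibre is smooth exactly when $f$ is 0-mutable. Whether such families give whole components, and whether all components arise in this way, remained conjectural; see [F1, §8] and [F2, Remark 4.6].

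### Statement of results

Laurent polynomials in $\mathbb C[N]$ are taken up to monomials. Call $f$ *admissible* if its restriction to each edge of its Newton polygon is a monomial times $(1+w^v)^\ell$, with $v$ primitive. The irreducible factors of an admissible polynomial can be scaled to be admissible.

Let $\rho\subset M_{\mathbb R}$ be a ray with primitive generator $n_\rho$, and let $v$ generate $n_\rho^\perp$. Write $f=\sum_{i\ge0}f^{(i)}$, graded by height above the minimum of $n_\rho$ on $\operatorname{Newt}f$. Put
$$\ell_\rho(f)=\operatorname{ord}_{1+w^v}f^{(0)},\qquad \kappa_{\rho,j}(f)=\min_i\big(\operatorname{ord}_{1+w^v}f^{(i)}+ij\big)\quad(j\ge1).$$
Both are additive on products, and $\kappa_{\rho,j}\le\ell_\rho$, with equality for $j\ge\ell_\rho$. The numbers $\kappa_{\rho,j}(f)$ record the mutations of $f$: the sum $\sum_i(1+w^v)^{ij-k}f^{(i)}$ is a Laurent polynomial exactly when $k\le\kappa_{\rho,j}(f)$.

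An irreducible admissible $f$ is *maximal* if every admissible $f'$ with the same Newton polygon and $\kappa(f')\ge\kappa(f)$ is irreducible and has $\kappa(f')=\kappa(f)$. A product is maximal if all its irreducible factors $f_a$ are. Its *type* is the multiset of pairs $(\operatorname{Newt}f_a,\kappa(f_a))$.

Call $\rho$ an *edge ray* if it is the inner normal ray of an edge of $F$. Let $\ell_\rho$ be the length of that edge, and put $\ell_\rho=0$ for other rays. Let $\mathbb A_F$ be the formal affine space of tuples of polynomials $(g_\rho(t),h_{\rho,j}(t))$, indexed by edge rays $\rho$ and $j\ge1$. Here $g_\rho$ is monic of degree $\ell_\rho$, $\deg h_{\rho,j}<\ell_\rho$, and the centre is $(t^{\ell_\rho},0)$.

Let $f=f_1\cdots f_k$ be admissible, with Newton polygon $F$ and irreducible factors $f_a$. Define $Z_f\subset\mathbb A_F$ as the locus where, for some $t_1,\dots,t_k$,
$$g_\rho=\prod_a(t-t_a)^{\ell_\rho(f_a)},\qquad \prod_a(t-t_a)^{\ell_\rho(f_a)-\kappa_{\rho,j}(f_a)}\ \Big|\ h_{\rho,j}.\tag{1}$$

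**Theorem 1.** *The miniversal base space of $(X,\partial X)$ has a closed embedding in $\mathbb A_F$ whose image is, set-theoretically, $\bigcup_fZ_f$. Its irreducible components are the $Z_f$ with $f$ maximal, one for each type. Their normalizations are smooth.*

**Theorem 2.** *The map $f\mapsto Z_f$ is a bijection from the 0-mutable polynomials with Newton polygon $F$ to the smoothing components.*

The forgetful map to the deformations of $X$ is smooth and identifies components and smoothing components [CFP, §2.2]. So Theorem 2 proves Conjecture A. Theorem 1 gives the description of all components proposed in [F1, §8], with maximality understood as above. We do not determine the nilpotent structure of the base.

The strong form of Conjecture B of [CFP] predicts that the smoothing components are themselves smooth. Example 6.1 disproves this, so passing to the normalization is necessary.

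**Method.** We identify the miniversal base with a space of scattering diagrams that have no poles in $t$ (§2). Their coefficients are series invariant under a Weyl group, which is usually infinite (§3). The main step shows, by non-archimedean analytic continuation, that if these coefficients have no poles then neither does any invariant series supported in a certain cone (§4). In suitable coordinates this condition is monomial and can be solved (§5). The use of mirror families for this problem was suggested in [CFP], and our coordinates are modelled on Looijenga's invariant theory [L].

**Conventions.** The base is in general infinite-dimensional. Its ring $R$ is a quotient of a power series ring in countably many variables, and a point over an Artin ring has finitely many nonzero coordinates. An *arc* is a continuous local homomorphism $R\to\mathcal O=\mathbb C[[s^{1/d}]]$, for some $d$. Closed sets and components refer to zero sets of elements of $R$ in the set of arcs. This is the usual notion for a finite-dimensional germ times a formal affine space, which is the setting of [CFP, §2.2]. A *smoothing component* is one containing an arc whose rigid-analytic generic fibre is smooth.

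## 2. The miniversal base as a space of scattering diagrams

Let $\widetilde M$ be the lattice of integral affine functions on $N$, and let $t=x^1$ correspond to the constant function $1$. Then
$$\mathcal O_X=\mathbb C[x^m:m\in\widetilde M,\ m|_F\ge0],\qquad \partial X=\{t=0\}.$$
We study deformations of $X$ together with a lift of $t$. This functor is smooth over the deformation functor of the pair. It has the same tangent space, because replacing $t$ by $(1+\varepsilon h)t$ is undone by $h$ times an Euler vector field. So the two functors have the same hull.

For a rational ray $\rho$, put $\xi_\rho=x^{n_\rho-\min_Fn_\rho}$. A *diagram* over an Artin local ring $A$ is a family
$$G_\rho\in1+\mathfrak m_A[t^{\pm1},\xi_\rho^{\pm1}],$$
with almost all $G_\rho=1$. Crossing $\rho$ acts on $A[\widetilde M]$ by $x^m\mapsto x^mG_\rho^{\langle\nu,m\rangle}$. Here $\nu\in N$ is the primitive normal that is positive on the side being left, paired with the linear part of $m$.

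The diagram is *consistent* if the composite around the origin is the identity. It is *regular* if no $t^{\ell_\rho}G_\rho$ contains a negative power of $t$.

There is a unique factorization
$$G_\rho=\varphi_\rho\Big(1+\sum_{j\ge1}e_{\rho,j}\xi_\rho^j\Big)\big(1+O(\xi_\rho^{-1})\big),\qquad \varphi_\rho-1,\ e_{\rho,j}\in\mathfrak m_A[t^{\pm1}].$$
We call $(\varphi,e)$ the *incoming data*. By the Kontsevich–Soibelman lemma [GPS, §1], consistent diagrams correspond bijectively to incoming data with $\sum_\rho n_\rho\log\varphi_\rho=0$. Indeed, at each order, an error term $x^m\partial$ with $m$ nonconstant is Hamiltonian, and is cancelled uniquely on the ray opposite to the linear part of $m$. Commutators produce no terms with $m$ constant.

A regular consistent diagram defines a deformation as follows. Cover $U=X\setminus\{0\}$ by the toric charts $U_\rho$ of the edges, and deform these to
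$$\operatorname{Spec}A[t,\xi_\rho^{\pm1},x_+,x_-]/(x_+x_--t^{\ell_\rho}G_\rho).$$
Inverting $x_\pm$ gives the trivial deformations of the charts $U_v$ of the two adjacent vertices, and these are related on the torus by crossing $\rho$. By regularity, the rays inside the normal cone of $v$ act by automorphisms of $U_v\times\operatorname{Spec}A$. We glue by these automorphisms, and consistency is the cocycle condition.

Since $X$ is Cohen–Macaulay of dimension three, $H^1(U,\mathcal O)=0$. So deformations of $U$ and of $X$ are equivalent. We write $X_\sigma$ for the deformation with incoming data $\sigma$.

Now restrict to incoming data supported on edge rays. In §3 we construct a change of coordinates $(\varphi,e)\mapsto(\tilde\varphi,\tilde e)$ on these data. It is the identity modulo terms quadratic in $e$, and $\tilde e_{\rho,j}$ lies in the ideal $(e_{\rho,i}:i\ge j)$. Let $\mathcal D(A)$ be the set of such data whose consistent diagram is regular and which satisfy
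$$\tilde\varphi_\rho-1,\ \tilde e_{\rho,j}\in t^{-1}\mathfrak m_A[t^{-1}].\tag{2}$$
This is a closed subscheme $\operatorname{Spf}R$ of a formal affine space.

**Proposition 2.1.** *The family $X_\sigma$ over $\mathcal D$ is miniversal.*

*Proof.* The sheaf of derivations killing $t$ is $\Theta=\mathcal O_X\otimes N$. Let $A'\to A$ be a small extension with kernel $I$, let $\sigma\in\mathcal D(A)$, and let $X'$ lift $X_\sigma$.

Each $U_\rho$ is a hypersurface, so $X'|_{U_\rho}$ is given by a regular lift $G'_\rho$ of $G_\rho$. Choose regular lifts on the other rays too. The gluing maps of $X'$ differ from those of $G'$ by elements of $I\otimes\Theta(U_v)$, and they compose to the identity on the torus. Hence the failure of consistency of $G'$ is a sum of terms $x^m\partial$ with $\max_Fm\ge0$.

If $m$ is nonconstant, then $x^m=t^i\xi_\rho^{-k}$ with $k>0$ and $i=\max_Fm\ge0$, and we cancel the term on $\rho$. If $m=i\ge0$ is constant, we cancel it by adding multiples of $t^i$ on edge rays. This produces a regular consistent lift.

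Its incoming data may violate (2), or be nontrivial on non-edge rays, but only by $I$-multiples of monomials $t^i\xi_\rho^j$ with $i,j\ge0$. On non-edge rays this uses regularity. These monomials lie in $\mathcal O_X$, so the first-order consistent diagram with these incoming terms is regular. Subtracting it gives a lift of $\sigma$ in $\mathcal D(A')$.

It remains to compare tangent spaces. Since $H^1(U,\Theta)=0$, a first-order deformation is determined by its classes in $T^1(U_\rho)=\mathbb C[t,\xi_\rho^{\pm1}]/(t^{\ell_\rho})$. These classes are the polar parts in $t$ of the $G_\rho$. The corrections above change no polar parts, so the tangent map is surjective. It is injective by (2). The standard smoothness criterion completes the proof. ∎

Call an arc *finite* if only finitely many $e_{\rho,j}$ are nonzero.

**Lemma 2.2.** *Let $\sigma$ be an arc of $\mathcal D$ and let $n\ge1$.*

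(a) *$\sigma$ is congruent modulo $s^n$ to a finite arc.*

(b) *If the generic fibre of $\sigma$ is a local complete intersection (lci), then $\sigma$ is congruent modulo $s^n$ to an arc with smooth generic fibre.*

*Proof.* We may take $s$ to be the uniformizer. Embed the universal family in an affine space, with codimension $c$ and ideal $\mathcal I=(Q_1,\dots,Q_k)$. Choose the generators so that any $c$ of them form a regular sequence on the central fibre. By flatness, $\mathcal I$ has a finite presentation compatible with base change.

For a set $S$ of $c$ indices, let $h$ be one of the minors generating the Fitting ideal of $\mathcal I/(Q_i:i\in S)$. Then $h\mathcal I\subset(Q_i:i\in S)$. So for any functions $b_i$ there is a homomorphism from $\mathcal I/\mathcal I^2$ to the structure sheaf with $Q_i\mapsto hb_i$ for $i\in S$. It defines a deformation over $R[\varepsilon]$, and hence, by versality, a vector field on $\mathcal D$. Flowing for a time in $s\mathcal O$ takes arcs to arcs. As $S$ varies, the minors $h$ have no common zero on the lci locus of any fibre.

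(a) Since $X$ is lci away from $0$, these vector fields realize at the origin all but finitely many weight spaces of $T^1$. So for large $J$ they realize the coordinate directions $t^{-k}$ in $\tilde e_{\rho,j}$, for all $j>J$ and $1\le k\le\ell_\rho$.

Enlarge $J$ so that $e_{\rho,j}\equiv0\pmod{s^n}$ for $j>J$. Finitely many flows with times in $s^n\mathbb C$ kill those coordinates modulo $s^{n+1}$. Modulo $s^{n+1}$ and for $j>J$, we have $\tilde e_{\rho,j}\equiv e_{\rho,j}$, and the coefficient of $\xi_\rho^j$ in $t^{\ell_\rho}G_\rho$ is $t^{\ell_\rho}e_{\rho,j}$. Regularity and (2) therefore give $e_{\rho,j}\equiv0\pmod{s^{n+1}}$. Iterate with the same $J$ and take the limit.

(b) Choose finitely many of the above homomorphisms that generate the normal bundle of the generic fibre. Their flows, with times $s^{n'}a_i$, give a family over the polydisc $|a_i|\le1$. For $n'\gg n$ its total space is smooth, by the Jacobian criterion. Generic smoothness for rigid spaces in characteristic zero [BH, §2] gives a smooth fibre over some classical point. ∎

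## 3. Looijenga pairs and corrected coordinates

### 3.1. The surfaces

A *Looijenga pair* $(Y,D)$ is a smooth projective rational surface with an anticanonical cycle of rational curves. Our cycles have at least three components. An *exceptional curve* is a $(-1)$-curve not in $D$. The pair is *generic* if no $(-2)$-curve is disjoint from $D$. In that case every negative curve is exceptional or lies in $D$.

The pair is *positive* if $D$ is not negative semidefinite. For a generic pair this is equivalent to $D$ supporting an ample divisor [GHK1, Lemma 6.9].

Fix a smooth complete fan $\Sigma$ containing the edge rays, with toric pair $(\bar Y,\bar D)$. Choose integers $J_\rho\ge0$, equal to zero on non-edge rays. Define two deformation-equivalent pairs:

- $Y$ is the blow-up of $J_\rho$ very general points on each $\bar D_\rho$. It is generic.
- $Y_0$ is obtained by blowing up $J_\rho$ times the point $p_\rho=\{w^v=-1\}$ of $\bar D_\rho$ and of its successive strict transforms.

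Identify their Picard groups, and write $E_{\rho,j}$ for the total transforms of the exceptional curves. On $Y_0$, every line bundle $L$ satisfies
$$L|_D\cong\mathcal O_D\Big(\sum(L\cdot D_\rho)p_\rho\Big).\tag{3}$$
This holds for the $E_{\rho,j}$, and admissible polynomials show that it holds for ample toric classes.

Let $\Delta$ be the set of $(-2)$-curves of $Y_0$ disjoint from $D$. It includes $\alpha_{\rho,j}=E_{\rho,j}-E_{\rho,j+1}$. By (3) and [GHK2, Proposition 3.4], the reflections $r_\alpha$ for $\alpha\in\Delta$ generate the whole Weyl group $W$ of the deformation class. This group acts by monodromy, and it preserves the nef cone of $Y$ and the set of its exceptional classes [GHK2]. A class is *dominant* if it is nonnegative on $\Delta$. Fix $H$ ample on $Y_0$; it is also ample on $Y$.

Let $\mathcal N$ and $\mathcal N_0$ be the closed convex cones spanned by the irreducible curves not in $D$, on $Y$ and on $Y_0$ respectively. Write $\omega=\omega^++\omega^-$ for a Zariski decomposition. For classes in these cones, $\omega^-$ contains no component of $D$, because its coefficients are convex and lower semicontinuous. Put $\Gamma=\mathcal N_0^\vee\cap\operatorname{Pic}Y$.

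**Lemma 3.1.** *$\Gamma$ is the set of dominant integral classes in $\mathcal N^\vee$.*

*Proof.* An irreducible curve on $Y_0$ not in $D$ is in $\Delta$, exceptional, or nef. In the last two cases its class lies in $\mathcal N$. So it suffices to prove $\mathcal N\subset\mathcal N_0$.

Take an integral ample class or an exceptional class on $Y$. Reflections that lower the $H$-degree write it as a dominant $W$-translate plus a nonnegative combination of $\Delta$. A dominant ample class is nef on $Y_0$. A dominant exceptional class is effective on $Y_0$ and is negative on one of its components. That component must be exceptional, and deforming it to $Y$ shows that the two classes are equal. ∎

A formal series $\sum a_\gamma z^\gamma$ is *homogeneous* if its *weight* $(\gamma\cdot D_\rho)_\rho$ is the same for all its terms. Let $\mathcal R$ be the set of homogeneous $W$-invariant series supported in $\mathcal N^\vee\cap\operatorname{Pic}Y$.

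### 3.2. The mirror family

We use the following results of Gross, Hacking and Keel [GHK1, §§2–3 and 5], valid for any generic pair.

**(G1) Wall functions.** Each rational ray of the tropicalization carries a function $\Phi_\rho=z^{D_\rho}(1+O(\xi^{-1}))$, where $D_\rho=0$ for non-boundary rays. This is the canonical wall function multiplied by the kink. Its coefficients are the *wall coefficients*. They are homogeneous series in effective classes. They are deformation invariant, and hence $W$-invariant.

**(G2) Contractions.** Let $Y\to Y'$ contract disjoint exceptional curves $E_i$, with $k_\rho$ of them meeting $D_\rho$. Put $c_i=z^{-E_i}$. Then
$$\Phi_\rho=\xi^{-k_\rho}\prod_{E_i\cdot D_\rho=1}(1+c_i\xi)\cdot z^{D'_\rho}\Phi^\circ_\rho.\tag{4}$$
Here $\Phi_\rho^\circ=1+O(\xi^{-1})$ involves only monomials $z^{\gamma'}c^\mu$ with $\gamma'$ effective on $Y'$ and $\mu\ge0$. At $c=0$, the function $z^{D'_\rho}\Phi^\circ_\rho$ is the wall function of $Y'$. If $Y'$ is toric, the $\Phi_\rho^\circ$ are the outgoing factors of the consistent diagram with incoming factors $\prod(1+c_i\xi)$ and kinks $z^{D'_\rho}$.

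This is [GHK1, Theorem 3.25], applied to a toric model of a corner blow-up of $Y'$. Contracting one curve at a time shows that the wall coefficients lie in $\mathcal R$.

**(G3) Theta functions.** Broken lines define a flat deformation of the Stanley–Reisner ring of the boundary cycle. It has a topological basis $\vartheta_p$, where $p=\sum p_\rho n_\rho$ has nonnegative coefficients and is supported on a cone. We have $\vartheta_0=1$, and the other $\vartheta_p$ have no constant term in the torus charts.

The coefficients of these expansions, and the structure constants, are formal sums of products of wall coefficients. A term $z^\gamma\vartheta_r$ occurs in $\vartheta_p\vartheta_q$ only if $\gamma\cdot D_\rho=p_\rho+q_\rho-r_\rho$ for all $\rho$.

On a positive pair, only finitely many integral pseudo-effective classes have a given weight. So if $Y'$ in (G2) is positive, every element of $\mathcal R$ is a power series in the $c_i$ with Laurent polynomial coefficients.

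Take $Y'=\bar Y$, and let $\sigma$ be incoming data with $e_{\rho,j}=0$ for $j>J_\rho$. We evaluate $\psi\in\mathcal R$ at $\sigma$ by substituting $t^{\ell_\rho}\varphi_\rho$ for $z^{\bar D_\rho}$, and $e_{\rho,j}$ for the $j$-th elementary symmetric function of the $c_{\rho,i}$. By (G2),
$$\Phi_\rho(\sigma)=\xi_\rho^{-J_\rho}t^{\ell_\rho}G_\rho.$$
Thus **the diagram of $\sigma$ is regular exactly when all wall coefficients evaluate to polynomials in $t$.**

In that case the theta functions are regular on every chart $U_v$, and hence on $X_\sigma$. They reduce to the monomial $\mathbb C[t]$-basis of $\mathcal O_X$. So they form an $A[t]$-basis of $\mathcal O(X_\sigma)$, with the evaluated structure constants.

We also need the following theorem of Lai and Zhou [LZ, §1.1].

**(LZ)** For a positive pair, the mirror family over $T_Y=\operatorname{Hom}(\operatorname{Pic}Y,\mathbb G_m)$ has a compactification with marked boundary, constructed from the theta basis and the kinks. With a marking of the Picard group, it is isomorphic to the universal family of marked pairs of the same deformation type, with the $(-2)$-curves disjoint from the boundary contracted. In particular its fibres have Du Val singularities, and its marked period map is an isomorphism.

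**Lemma 3.2.** *For a positive generic pair, $T_Y/W$ is smooth, and finitely many wall coefficients define a monomorphism from it to an affine space.*

*Proof.* The monodromy group is finite, since $D^\perp$ is negative definite. We first show that it equals $W$. Consider the pair with trivial marked period. Modulo $W$, a monodromy element preserves its nef cone. By the Torelli theorem [GHK2], it is then induced by an automorphism fixing $D$ pointwise. A power of this automorphism preserves all the markings and so is trivial. An automorphism of finite order fixing both branches at a node is the identity.

Points of $T_Y$ with equal wall coefficients give isomorphic pairs with marked boundary, so their periods lie in one $W$-orbit. Since the wall coefficients are $W$-invariant, the period isomorphism normalizes $W$. It follows that the wall coefficients separate the points of $T_Y/W$.

Near a point $p$, the torus $T_Y$ is the universal deformation space of the minimal resolution of the fibre, with its marked boundary. By Burns–Wahl [BW], the deformation space of the singular marked pair is smooth. It is the quotient by the reflections in the contracted curves, and these reflections fix $p$. There are no local-to-global obstructions, since $H^2(T(-\log D))$ is dual to a subspace of $H^0(\Omega^1)=0$.

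This quotient map factors through $T_Y/W$, because the family descends. Comparing degrees shows that $T_Y/W$ is locally isomorphic to the deformation space of the singular pair. So it is smooth. A tangent vector killed by all wall coefficients gives a trivial deformation, and is therefore zero.

By Noetherianity, finitely many wall coefficients separate points and tangent vectors. ∎

### 3.3. Corrected coordinates

For $\alpha\in\Delta$, let $O_\alpha$ be the orbit of $0$ in the free abelian group on $\Delta$ under the affine reflections
$$\eta\mapsto\eta+(\delta_{\alpha\beta}+\eta\cdot\beta)\beta,\qquad\beta\in\Delta.$$
This is a translate of the Weyl orbit of a fundamental weight in a Kac–Moody root system. So it consists of nonnegative combinations of $\Delta$, and each nonzero element involves $\alpha$. Define
$$u_\alpha=\sum_{\eta\in O_\alpha}z^\eta,\qquad \Psi(\gamma)=z^\gamma\prod_{\alpha\in\Delta}u_\alpha^{\gamma\cdot\alpha}.$$
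These converge formally with respect to the $H$-degree. The map $\Psi$ is multiplicative, and $r_\beta u_\alpha=z^{-\delta_{\alpha\beta}\beta}u_\alpha$. Put
$$\tilde g_\rho=\Psi(\bar D_\rho),\qquad \tilde e_{\rho,j}=\Psi(-E_{\rho,1}-\dots-E_{\rho,j}).$$

**Lemma 3.3.**

(a) *If $\gamma\in\Gamma$, then $\Psi(\gamma)\in\mathcal R$. Every element of $\mathcal R$ is a formal linear combination of such series of the same weight.*

(b) *$\tilde g_\rho$ and $\tilde e_{\rho,j}$ are power series in $e$, congruent to $z^{\bar D_\rho}$ and $e_{\rho,j}$ modulo $(e)^2$. Also, $\tilde e_{\rho,J_\rho}$ is $e_{\rho,J_\rho}$ times a unit. Setting $e_{\rho,J_\rho}=0$ gives the corresponding series for $J_\rho-1$.*

*Proof.* (a) For dominant $\gamma$, the series $\Psi(\gamma)$ is $W$-invariant and supported in $\gamma+\mathbb N\Delta$. Any $\omega$ in the interior of $\mathcal N$ has a dominant translate $\omega_0$, found by minimizing $\omega\cdot wH$ over $w\in W$. By invariance, $\omega$ is at least $\omega_0\cdot\gamma\ge0$ on the support of $\Psi(\gamma)$. So $\Psi(\gamma)\in\mathcal R$.

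Conversely, a term of least $H$-degree in an element of $\mathcal R$ is dominant, so its exponent lies in $\Gamma$. Subtract a multiple of the corresponding $\Psi(\gamma)$ and repeat.

(b) Consider the series $u_\alpha$ with $\alpha$ not of the form $\alpha_{\rho,j}$, and the series $c_{\rho,1}\cdots c_{\rho,j}u_{\alpha_{\rho,j}}$. They are symmetric in the variables $c$ on each ray. They contain no negative power of any last variable $c_{\rho,J_\rho}$, since $E_{\rho,J_\rho}$ is an irreducible curve on $Y_0$. So they are power series in $e$.

Their terms involving only the roots $\alpha_{\rho,i}$ sum to $1$ and $e_{\rho,j}$ respectively. Any other root is a curve meeting the torus, and its image in $\bar Y$ meets at least two boundary divisors. So the remaining terms have positive degree on two rays, and lie in $(e)^2$. This gives the first two assertions.

Finally, the curves in $\Delta$ disjoint from $E_{\rho,J_\rho}$ are exactly those for $J_\rho-1$. Terms involving any other root are divisible by $c_{\rho,J_\rho}$. ∎

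Setting $\tilde\varphi_\rho=t^{-\ell_\rho}\tilde g_\rho(\sigma)$ and letting $J$ grow gives the coordinate change used in §2.

Every $\gamma\in\Gamma$ has the form $\sum a_\rho\bar D_\rho-\sum\mu_{\rho,j}E_{\rho,j}$ with $\mu_{\rho,1}\ge\dots\ge\mu_{\rho,J_\rho}\ge0$. With $\mu_{\rho,J_\rho+1}=0$, we get
$$\Psi(\gamma)=\prod\tilde g_\rho^{\,a_\rho}\prod\tilde e_{\rho,j}^{\,\mu_{\rho,j}-\mu_{\rho,j+1}}.\tag{5}$$

## 4. The extension theorem

Let $K=\mathbb C((s^{\mathbb R}))$ be the Hahn series field. It is algebraically closed and spherically complete. We work with Berkovich spaces over $K$.

Define the proper map $\operatorname{trop}:T_Y^{\rm an}\to\operatorname{Pic}(Y)_{\mathbb R}$ by $\operatorname{val}z^\gamma(q)=\operatorname{trop}(q)\cdot\gamma$. Let $\mathcal U$ be the preimage of the interior $\mathcal N^\circ$. Every element of $\mathcal R$ converges on $\mathcal U$.

For a real combination $B=\sum b_\rho D_\rho$, let $s^B$ act on $T_Y$ by $z^\gamma\mapsto s^{B\cdot\gamma}z^\gamma$. This action commutes with $W$. It multiplies a homogeneous series $\psi$ by a constant, which we write $s^{B\cdot\psi}$.

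We use a standard consequence of the cone theorem. A nef real class $P$ with $P^2=0$ and $P\cdot D>0$ is a multiple of the fibre class of a conic bundle. The fibre has degree two on $D$, so some component of $D$ is vertical.

**Lemma 4.1.**

(a) *Every $\omega\in\mathcal N^\circ$ can be written as $\omega=B+\sum m_iE_i$, where $B=\sum b_\rho D_\rho$, all $b_\rho$ and $m_i$ are positive, and the $E_i$ are disjoint exceptional curves whose contraction $Y'$ is positive.*

(b) *For $\epsilon>0$, the set $\mathcal N_\epsilon=\{\omega\in\mathcal N:\omega^+\cdot D_\rho\ge\epsilon\text{ for all }\rho\in\Sigma\}$ is closed and lies in $\mathcal N^\circ$.*

(c) *If $q\in\mathcal U$ has $\operatorname{trop}q=\omega$ and $\rho\in\Sigma$, then the least valuation of a coefficient of $\Phi_\rho(q)$ is $\omega^+\cdot D_\rho$.*

*Proof.* (a) Take $r>0$ maximal such that $\omega-rD$ is pseudo-effective. Let $P+P'$ be its Zariski decomposition, so that $P^2=0$. If $P\ne0$, then $0<P\cdot\omega=rP\cdot D$, since $\omega$ is big. In that case, represent $P$ by a multiple of a conic fibre containing a component of $D$.

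The components of $P+P'$ outside $D$ are exceptional curves, and they are disjoint. For $P=0$ this follows from negative definiteness. For $P\neq 0$, two that met would form a whole fibre, which can neither be our chosen fibre nor lie in $P'$. After contracting them, the image of $\omega$ is big and is supported on the boundary. So $Y'$ is positive.

(b) The number $\omega^+\cdot D_\rho$ is the minimum of $\omega\cdot(D_\rho+\sum E)$ over sets of disjoint exceptional curves meeting $D_\rho$. So $\mathcal N_\epsilon$ is closed.

For $\omega\in\mathcal N_\epsilon$, the class $\omega^+$ is big, since otherwise some component of $D$ would be vertical. Its null curves are disjoint exceptional curves. Hence it is an ample class plus a nonnegative combination of these curves, and $\omega\in\mathcal N^\circ$.

(c) Apply (4) to the contraction of $\omega^-$. Then $|c_i|<1$ and $\operatorname{val}z^{D'_\rho}=\omega^+\cdot D_\rho$. The series $\Phi_\rho^\circ$ has coefficients of norm at most $1$ and constant term $1$. The claim follows. ∎

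**Theorem 4.2.** *Let $\sigma$ be a finite arc of $\mathcal D$, and let $J_\rho$ be the degree of $1+\sum e_{\rho,j}\xi^j$. Then, for every $\psi\in\mathcal R$, the series $\psi(\sigma)\in\mathcal O\langle t^{\pm1}\rangle$ has no negative powers of $t$.*

*Moreover, there is an effective real divisor $B_0$ supported on $D$ with the following property. Suppose that $a\in K$ has $|a|\le1$, and that $\Psi(\gamma)(\sigma)$ is nonzero at $t=a$ for some $\gamma\in\Gamma$ ample on $Y$. Then there is $q\in\mathcal U(K)$ with $\psi(q)=s^{B_0\cdot\psi}\psi(\sigma)(a)$ for all $\psi\in\mathcal R$.*

*Proof.* Let $\mathbb D$ be the closed unit disc with coordinate $t$, and let $\zeta_0$ be its Gauss point.

**Step 1: the starting point.** Over a finite extension of the completed residue field $\mathcal H(\zeta_0)$, the data $\sigma$ define a point of $T_Y$ with $|z^{\bar D_\rho}|=1$ and $0<|c_{\rho,i}|<1$.

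Choose $B_0=\sum b_\rho D_\rho$ with $0<b_\rho<\operatorname{val}c_{\rho,i}$ and with $\sum b_\rho\bar D_\rho$ ample on $\bar Y$. Translating by $s^{B_0}$ gives a point $q_0$ whose tropicalization has positive part $\sum b_\rho\bar D_\rho$. So $\operatorname{trop}q_0\in\mathcal N_\epsilon$ for some $\epsilon>0$.

For a wall coefficient $\chi$, put $\hat\chi=s^{B_0\cdot\chi}\chi(\sigma)$. By regularity, $\hat\chi$ is analytic on $\mathbb D$. Consider the closed subset
$$\mathcal Z=\{(\zeta,q):\chi(q)=\hat\chi(\zeta)\text{ for all wall coefficients }\chi\}$$
of the Berkovich product $\mathbb D\times\mathcal U$. It contains $(\zeta_0,q_0)$. The maximum principle and Lemma 4.1(c) give
$$\operatorname{trop}q\in\mathcal N_\epsilon\quad\text{for all }(\zeta,q)\in\mathcal Z.\tag{6}$$

**Step 2: local lifting.** Let $(\zeta,q)\in\mathcal Z$. We find a finite subgroup $W_1\subset W$ and wall coefficients $\chi_1,\dots,\chi_r$ such that
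$$\{\chi_i=\hat\chi_i\text{ for }i=1,\dots,r\}\subset\mathbb D\times(\mathcal U/W_1)\tag{7}$$
maps isomorphically onto a neighbourhood of $\zeta$, near the image of $(\zeta,q)$.

Apply Lemma 4.1(a) to $\operatorname{trop}q$ and rescale by $s^{-B}$. Now $q=(p,c)$, where $p$ is an integral point of $T_{Y'}$ and $|c_i|<1$. Let $W_1$ be the product of $W(Y')$ with the groups permuting the $E_i$ on each boundary component. Let $e'_{\rho,j}$ be the elementary symmetric functions of the $c_i$. The wall coefficients lie in $\mathcal O(T_{Y'}/W(Y'))[[e']]$.

By (4), at $e'=0$ they restrict to the wall coefficients of $Y'$. Also, for $1\le j\le k_\rho$, the coefficient of $\xi^{j-k_\rho}$ in $\Phi_\rho$ is $z^{D'_\rho}e'_{\rho,j}$ modulo the $e'_{\rho,i}$ with $i>j$. By Lemma 3.2, we can therefore choose wall coefficients $\chi_1,\dots,\chi_r$ that are étale coordinates at the reduction $(\tilde p,0)$ of $q$ in the quotient. Thus (7) is étale over $\mathbb D$ at our point.

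All wall coefficients take their values at $q$ in $\mathcal H(\zeta)$. By the monomorphism in Lemma 3.2, $\tilde p$ is defined over the residue field of $\mathcal H(\zeta)$. By Hensel's lemma, the image of $q$ is defined over $\mathcal H(\zeta)$. An étale map with trivial residue field extension is a local isomorphism [Be, Theorem 3.4.1]. This proves the claim.

**Step 3: maximal continuation.** A *continuation* on a connected open set $\Omega\ni\zeta_0$ is a family of analytic functions $(\hat\psi)_{\psi\in\mathcal R}$ with two properties:

- $\hat\psi(\zeta_0)=\psi(q_0)$ for all $\psi$;
- above each $\zeta\in\Omega$ there is a point $(\zeta,q)\in\mathbb D\times\mathcal U$ at which $\hat\psi(\zeta)=\psi(q)$ for all $\psi$.

Step 2 gives a continuation near $\zeta_0$. An analytic function on a connected open subset of $\mathbb D$ is determined by its value at a non-classical point. So continuations are unique, and they agree with the functions $\hat\chi$ of Step 1. Since $\mathbb D$ is a tree, intersections of connected open sets are connected. Hence there is a largest domain $\Omega$ of continuation.

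Let $\gamma\in\Gamma$ be ample on $Y$, and put $\psi_0=\Psi(\gamma)$. We claim:

(∗) *$\hat\psi_0$ tends to zero along the path from $\zeta_0$ to any point $\zeta\in\overline\Omega\setminus\Omega$.*

Suppose not. Then there are non-classical points $\zeta_i\to\zeta$ on this path at which $\operatorname{val}\hat\psi_0$ is bounded. Choose corresponding points $q_i$ with $\operatorname{trop}q_i$ dominant. Then
$$\operatorname{trop}(q_i)\cdot\gamma\le\operatorname{val}\psi_0(q_i).$$
By (6) and ampleness of $\gamma$, the classes $\operatorname{trop}q_i$ lie in a compact subset of $\mathcal N^\circ$. So the points $(\zeta_i,q_i)$ have a cluster point $(\zeta,q)\in\mathcal Z$.

Step 2 gives a map from a connected neighbourhood of $\zeta$ to $\mathcal U/W_1$, whose graph contains the image of some $(\zeta_i,q_i)$. The pullback of each $\psi\in\mathcal R$ agrees with $\hat\psi$ at $\zeta_i$, and hence on the overlap with $\Omega$. This enlarges $\Omega$, a contradiction.

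**Step 4: the complement of $\Omega$ is finite.** Take $\gamma=\bar H-\sum E_{\rho,j}$ with $\bar H$ sufficiently ample on $\bar Y$. This class is nef on $Y_0$ and ample on $Y$. By (5), Lemma 3.3(b) and the choice of $J$, we have $\hat\psi_0\ne0$.

On the non-classical points of $\Omega$, the function $\operatorname{val}\hat\psi_0$ is nonnegative and piecewise linear with integer slopes. Orient the tree away from $\zeta_0$. At every non-classical point other than $\zeta_0$, the incoming slope is the sum of the outgoing slopes. At $\zeta_0$, only finitely many slopes are nonzero.

No slope is negative. Otherwise, take a maximal descending path with negative slopes. It has finite length, since the function is nonnegative. So its endpoint is non-classical, and lies in $\Omega$ by (∗). The balancing of slopes then prolongs the path, a contradiction.

Consequently all slopes are bounded by the sum $d$ of the slopes at $\zeta_0$. By (∗), every point of $\overline\Omega\setminus\Omega$ is at infinite distance from $\zeta_0$, so it is classical. The slope is at least one along the whole path to it, so there are at most $d$ such points. Classical points are ends of the tree, so $\mathbb D\setminus\Omega$ is this finite set.

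Every $\hat\psi$ is bounded by $1$, because $\psi$ is supported in $\mathcal N^\vee$. So it extends analytically to $\mathbb D$, which proves the first assertion. The second follows from (∗), which shows that $a\in\Omega$. ∎

## 5. Proof of Theorem 1

Let $f$ be admissible, with all its edges normal to edge rays. Its zero curve has strict transform $C_f$ on $Y_0$, and
$$C_f\cdot\bar D_\rho=\ell_\rho(f),\qquad C_f\cdot(E_{\rho,1}+\dots+E_{\rho,j})=\kappa_{\rho,j}(f).\tag{8}$$
Indeed, the $j$-th exceptional divisor defines the valuation giving weight $1$ to $1+w^v$ and weight $j$ to a monomial equation of $\bar D_\rho$. If $J_\rho\ge\ell_\rho(f)$ for all $\rho$, then $C_f$ is disjoint from $D$.

**Lemma 5.1.** *Let $\beta\in\mathcal N_0$ be integral, with $\beta\cdot D_\rho=0$ on non-edge rays. Then there is an admissible $f$, with edges normal to edge rays, such that $\ell_\rho(f)=\beta\cdot\bar D_\rho$ and $\kappa_{\rho,j}(f)\ge\beta\cdot(E_{\rho,1}+\dots+E_{\rho,j})$ for $j\le J_\rho$.*

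*Proof.* We first represent $\beta$ by an effective $\mathbb Q$-divisor $C$ meeting $D$ only at the points $p_\rho$. The components of $\beta^-$ have this property by (3). For an integral multiple $P$ of $\beta^+$, if $P\neq 0$, there are three cases.

- If $P$ is big, then $H^1(P-D)=0$ by Kawamata–Viehweg vanishing. So the section of $P|_D$ given by (3) lifts.
- If $P^2=0<P\cdot D$, use the conic fibre through the point $p_\rho$ of a horizontal component. Since the horizontal part of $D$ has degree two, this fibre contains no component of $D$. By (3), its other intersection with $D$ is also a marked point.
- If $P^2=P\cdot D=0$, then $P|_D$ is trivial and $H^1(P)$ surjects onto $H^1(\mathcal O_D)$. Riemann–Roch gives $h^0(P)\ge2$. By the Hodge index theorem, the moving part is proportional to $P$ and is free. Its general member misses $D$.

Blow up further, to $J'_\rho>J_\rho$ on edge rays, until the strict transform of $C$ misses the boundary. Call the new surface $Y_1$, and put
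$$\beta'=\beta-\sum(\beta\cdot D_\rho)E_{\rho,J'_\rho}.$$
This class is the strict transform of $C$ plus a nonnegative rational combination of the $\alpha_{\rho,j}$. So $k\beta'\sim C'$ for some $k\ge2$ and some effective divisor $C'$ disjoint from $D$.

Let $\hat Y$ resolve the associated $k$-fold cyclic cover. The cover is étale over $D$; let $\hat D$ be the preimage. The map $H^1(\hat Y,\mathcal O)\to H^1(\hat D,\mathcal O)$ is zero, since $\operatorname{Pic}^0\hat Y$ is proper and $\operatorname{Pic}^0\hat D$ is a torus.

Put $L=\beta'-\lfloor C'/k\rfloor$. Passing to an eigenspace shows that $H^1(Y_1,-L)\to H^1(D,-L)$ is zero. By Serre duality, $H^0(Y_1,L)\to H^0(D,L)$ is surjective. The bundle $L|_D$ is trivial by (3). Hence $\beta'$ has an effective integral representative disjoint from $D$.

The image of this representative in $\bar Y$ meets the boundary only at the $p_\rho$, so it is the curve of an admissible $f$. Thus $\beta'=C_f+\sum n_{\rho,j}\alpha_{\rho,j}$ with $n_{\rho,j}\ge0$, and (8) gives the result. ∎

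Map $\mathcal D$ to $\mathbb A_F$ by taking the polynomial parts in $t$ of $\tilde g_\rho$ and $\tilde g_\rho\tilde e_{\rho,j}$. By regularity and (2), this map is injective on tangent spaces, so it is a closed embedding.

Each $Z_f$ is closed and irreducible. Indeed, (1) imposes no condition on $h_{\rho,j}$ for $j\ge\ell_\rho$, and in the remaining coordinates $Z_f$ is the image of a formal affine space under a finite map. Only finitely many types occur.

**Each $Z_f$ lies in $\mathcal D$.** Given a point of $Z_f$ over an Artin quotient of $\mathcal O$, define $\sigma$ by $\tilde g_\rho=g_\rho$ and $\tilde e_{\rho,j}=h_{\rho,j}/g_\rho$. These data satisfy (2). Take $J$ large. By (1), (5) and (8), for every $\gamma\in\Gamma$,
$$\Psi(\gamma)(\sigma)=\prod_a(t-t_a)^{C_{f_a}\cdot\gamma}\times(\text{a polynomial in }t).\tag{9}$$
The exponents are nonnegative by the definition of $\Gamma$. By Lemma 3.3(a), all wall coefficients are polynomials. So $\sigma\in\mathcal D$.

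**Every arc lies in some $Z_f$.** By Lemma 2.2(a), it suffices to treat a finite arc $\sigma$. Choose $J$ as in Theorem 4.2.

The classes $\bar D_\rho-E_{\rho,1}-\dots-E_{\rho,j}$, for $0\le j\le J_\rho$, lie in $\Gamma$. They are effective, supported over $\bar D_\rho$, and nonnegative on each curve contracted to $\bar Y$. So Theorem 4.2 and (2) show that $g_\rho=\tilde g_\rho$ and $h_{\rho,j}=\tilde g_\rho\tilde e_{\rho,j}$ are polynomials.

Extend $\mathcal O$ so that the $g_\rho$ split, and let $a$ be a root of their product. Choose an integral class $\beta$ with
$$\beta\cdot\bar D_\rho=\operatorname{ord}_ag_\rho,\qquad \beta\cdot(E_{\rho,1}+\dots+E_{\rho,j})=-\operatorname{ord}_a\tilde e_{\rho,j}\quad\text{whenever }\tilde e_{\rho,j}\ne0.$$
Here $g_\rho=1$ on non-edge rays. Let $S$ be the set of $\alpha_{\rho,j}$ with $\tilde e_{\rho,j}=0$; recall that $\tilde e_{\rho,J_\rho}\ne0$. Adding elements of $S$ to $\beta$ preserves these equations.

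By (5) and Theorem 4.2, $\beta$ is nonnegative on $\Gamma\cap S^\perp$. The cone $\mathcal N_0^\vee\cap S^\perp$ has nonempty interior in $S^\perp$, so its rational points are dense. By duality, $\beta$ lies in the closure of $\mathcal N_0+\mathbb RS$.

The curves in $S$ form a negative definite configuration, so orthogonal projection to $S^\perp$ maps $\mathcal N_0$ into itself. Hence the projection of $\beta$ lies in $\mathcal N_0$. After adding large multiples of the elements of $S$, we have $\beta\in\mathcal N_0$.

Lemma 5.1 now gives an admissible $f_a$ with
$$\operatorname{ord}_ag_\rho=\ell_\rho(f_a),\qquad \operatorname{ord}_ah_{\rho,j}\ge\ell_\rho(f_a)-\kappa_{\rho,j}(f_a).$$
The product $f=\prod_af_a$ has Newton polygon $F$. Factoring each $f_a$ further and using additivity gives $\sigma\in Z_f$.

**The components.** Fix $J_\rho\ge\ell_\rho$. Define a *test arc* of $Z_f$ by choosing distinct $t_a$ and setting
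$$h_{\rho,j}=s\prod_a(t-t_a)^{\ell_\rho(f_a)-\kappa_{\rho,j}(f_a)}\quad(j\le J_\rho),\qquad h_{\rho,j}=0\quad(j>J_\rho).$$
Suppose this arc lies in $Z_{f'}$. Comparing orders at $t_a$ shows that the factors of $f'$ group into products $f'_a$ with
$$\operatorname{Newt}f'_a=\operatorname{Newt}f_a,\qquad\kappa(f'_a)\ge\kappa(f_a).$$
Conversely, such a grouping implies $Z_f\subset Z_{f'}$.

Hence $Z_f$ is a component exactly when $f$ is maximal, and distinct types give distinct components. A test arc of a component lies on no other component.

Finally, group the factors of $f$ by type, and form the monic polynomial $\prod(t-t_a)$ for each group. The coefficients of these polynomials, together with those of the quotients in (1), parametrize $Z_f$ by a formal affine space. This parametrization is finite and generically injective, so it is the normalization. ∎

## 6. Proof of Theorem 2

Take $J_\rho\ge\ell_\rho$. We use the following theorem of [CFP, §3]: a polynomial $f$ with Newton polygon $F$ is 0-mutable if and only if it is admissible and every $C_{f_a}$ is a $(-2)$-curve.

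Such an $f$ is maximal and is determined by its type. Indeed, suppose $f'_a$ has the same polygon as $f_a$ and $\kappa(f'_a)\ge\kappa(f_a)$. By (8), $C_{f_a}$ is linearly equivalent to $C_{f'_a}$ plus a nonnegative combination of the $\alpha_{\rho,j}$. A $(-2)$-curve is rigid, so $f'_a=f_a$.

It remains to show that $Z_f$ contains a smoothing exactly when every $C_{f_a}$ is a $(-2)$-curve.

### Any other factor forces a singularity

Suppose $C=C_{f_a}$ is not a $(-2)$-curve. It is disjoint from $D$, so by adjunction it has positive arithmetic genus. Hence $C-D\sim K_{Y_0}+C$ is effective.

Let $\sigma$ be any arc of $Z_f$. We work modulo each power of $s$, with $J$ large enough, and then pass to the limit. Let $\tau$ be the coefficient of $\vartheta_0$, that is, the constant term in a torus chart.

For $p,q\ne0$, the structure constant $\tau(\vartheta_p\vartheta_q)$ lies in $\mathcal R$. By (G3) and Lemma 3.3(a), it is a combination of series $\Psi(\gamma)$ with $\gamma\in\Gamma$ and $\gamma\cdot D_\rho=p_\rho+q_\rho\ge0$. Such a class $\gamma$ is nef on $Y_0$. Therefore
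$$C\cdot\gamma\ge D\cdot\gamma\ge2.$$
By (9), $\tau(\vartheta_p\vartheta_q)$ is divisible by $(t-t_a)^2$. So $\tau$ induces an $\mathcal O[t]$-algebra homomorphism
$$\mathcal O(X_\sigma)\to\mathcal O[t]/(t-t_a)^2.$$
This gives a point $o$ of the generic fibre at which $dt\ne0$.

The form $\Omega=d\log x_1\wedge d\log x_2$ is preserved by wall crossing. It generates the dualizing sheaf relative to $t$ on the charts of §2, and hence everywhere. It defines a bracket $\{u,v\}=(du\wedge dv)/\Omega$.

If the generic fibre were smooth at $o$, the map $t$ would be smooth there, and some bracket would be nonzero at $o$. But brackets of Laurent monomials have no constant term. So $\tau(\{u,v\})=0$ for all $u,v$, and every bracket vanishes at $o$. Hence the generic fibre is singular at $o$.

### 0-mutable polynomials give smoothings

Suppose all $C_{f_a}$ lie in $\Delta$, and let $\sigma$ be a test arc. We show that its generic fibre is lci. Lemma 2.2(b) then gives smoothings arbitrarily close to $\sigma$. Those close enough lie in $Z_f$, since $\sigma$ is on no other component.

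By (5), $\Psi(\gamma)(\sigma)$ is a power of $s$ times $\prod(t-t_a)^{C_{f_a}\cdot\gamma}$. So $\Psi(H)(\sigma)$ vanishes only at the $t_a$. For $\alpha=C_{f_a}$, the class $\gamma=H+r_\alpha H$ lies in $\Gamma$, is ample on $Y$, and is orthogonal to $\alpha$. So $\Psi(\gamma)(\sigma)$ is nonzero at $t_a$. The second part of Theorem 4.2 therefore applies at every value of $t$.

We next write equations for the fibres. Put $y_\rho=\vartheta_{n_\rho}$ for $\rho\in\Sigma$. The monomials in $y$ supported on cones of $\Sigma$ form a topological basis of the theta algebra. Expanding the generators of the Stanley–Reisner ideal in this basis gives homogeneous equations $Q(z,y)$ with coefficients in $\mathcal R$. By flatness, the Stanley–Reisner syzygies lift to homogeneous syzygies of these equations.

For a positive contraction $Y'$ as in (G2), the equations and syzygies are power series in $c$ with polynomial coefficients. At $c=0$ they give the equations and syzygies of the mirror family of $Y'$, by graded Nakayama. In particular, taking $Y'=\bar Y$, the equations $Q(\sigma,y)$ define $X_\sigma$.

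Take a $K$-point of the generic fibre. By Theorem 4.2, after rescaling by $s^{B_0}$, the fibre of $t$ through it is given by $Q(q,y)=0$ for some $q\in\mathcal U(K)$. Our point satisfies $|y_\rho|\le1$.

Write $\operatorname{trop}q=\omega=B+\sum m_iE_i$ as in Lemma 4.1(a). Let $\lambda\in[0,1]$ be maximal such that $\operatorname{val}y_\rho\ge\lambda b_\rho$ for all $\rho$. Rescale $q$ by $s^{-\lambda B}$ and $y_\rho$ by $s^{-\lambda b_\rho}$. By homogeneity, this does not change the germ. There are two cases.

- If $\lambda<1$, then $\omega-\lambda B\in\mathcal N^\circ$, since $\omega-B\in\mathcal N$. The equations reduce to those of the Stanley–Reisner surface. Our point reduces to a point other than the origin, where that surface has at worst normal crossings.
- If $\lambda=1$, the equations reduce to those of a fibre of the mirror family of $Y'$ over its torus. By (LZ), this fibre has Du Val singularities.

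In both cases the reduction is lci at the reduced point. The syzygies lift, so by Nakayama's lemma our germ is lci too. The generic fibre of $\sigma$ is flat over the disc with lci fibres, so it is lci. This proves Theorem 2. ∎

**Example 6.1 (a non-normal smoothing component).** Let
$$f=(1+x)(1+y)(1+xy)(1+x+xy)(1+y+xy).$$
This polynomial is 0-mutable, and its Newton polygon is twice the standard hexagon. Let $a_1,a_2$ be the parameters of the two triangles, and $b_1,b_2,b_3$ those of the three segments.

On $Z_f$, the six polynomials $g_\rho$ are $(t-a_i)(t-b_j)$, and the $h_{\rho,j}$ are unconstrained. The normalization has coordinates $a_i,b_j$ together with the coefficients of the $h_{\rho,j}$. It identifies the point $(a,a,-a,-a,-a)$ with its negative. So the smoothing component $Z_f$ is not normal.
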